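\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\step}[1]{\medskip\noindent\fbox{#1}\ }

\title{Pure phases and classical limit of the\\ quantum Heisenberg ferromagnet}
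\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all translation invariant equilibrium states of the quantum Heisenberg ferromagnet on $\ZZ^d$, for every dimension, spin and positive temperature.
They are the mixtures of the rotations of a single factor state, so that the pure phases form either a point or a sphere.
This allows us to compute classical limits of Gibbs states on the algebra of macroscopic observables introduced by Drago and van de Ven.
The proof has two main ingredients.
The first imitates an antiferromagnetic perturbation by time-dependent ferromagnetic couplings, to which the Lee--Yang theorem still applies.
The second is an inequality which bounds truncated correlations of arbitrary local observables by the transverse two-point function.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we classify the translation invariant equilibrium states of the quantum Heisenberg ferromagnet at all temperatures, and we apply the classification to the classical limit of its Gibbs states.
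The main result is Theorem~\ref{Thm: classification}.

In the $C^*$-algebraic approach to the classical limit, a growing family of quantum systems is completed by a commutative algebra of macroscopic observables.
Symmetry breaking is then read off from the probability measure to which the ground states or Gibbs states converge.
For mean-field models see \cite{LMV,vdV}.
Drago and van de Ven \cite{DvdV} constructed the commutative algebra for translation invariant spin chains, and proposed it as a setting for phase transitions in the Heisenberg model.
The limit of the Gibbs states is a measure on the set of equilibrium states, so this set has to be understood first.

The problem involves the following objects.
\begin{enumerate}
\item
The \textbf{model}.
Fix $d\geq1$, a spin $s\in\{\frac12,1,\frac32,\ldots\}$, an inverse temperature $\beta>0$, and an even, finitely supported function $J\colon\ZZ^d\to[0,\infty)$ with $J(0)=0$ and $J(x)>0$ for $|x|=1$.
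On the torus $\Lambda_L=(\ZZ/L\ZZ)^d$, which has $N=L^d$ sites, set
\[
H_L=\sum_{\{x,y\}}J(x-y)\,(s^2-\bS_x\cdot\bS_y),\qquad M_L=\sum_xS^3_x,\qquad Z_L(h)=\Tr e^{-\beta H_L+hM_L}.
\]
We denote the corresponding Gibbs state by $\rho_{L,h}$.
The pressure is $p(h)=\lim_LN^{-1}\log Z_L(h)$, and the spontaneous magnetization is $m_*=p'(0^+)$.

\item
The \textbf{equilibrium states}.
These are the translation invariant $\beta$-KMS states of the infinite system in zero field.
They form a convex set $\cE$.
A \textbf{pure phase} is an element of $\cE$ which is a factor state, that is, extremal among all KMS states.

\item
The \textbf{classical limit}.
Let $\gamma_x$ be the translation by $x$.
For a local observable $A$ and large $L$, put $\overline A_L=N^{-1}\sum_{x\in\Lambda_L}\gamma_x(A)$.
For $d=1$ these are the $\gamma$-sequences of \cite{DvdV}.
Since $\|[\overline A_L,\overline{A'}_L]\|=O(1/N)$, their classes modulo null sequences generate a commutative $C^*$-algebra $[B]^\infty_\gamma$.
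A sequence of states $\rho_L$ has as classical limit the probability measure $\mathsf P$ on translation invariant states if, for all local $A^{(1)},\ldots,A^{(k)}$,
\begin{equation}\label{Eq: classical limit}
\lim_{L\to\infty}\rho_L\big(\overline{A^{(1)}}_L\cdots\overline{A^{(k)}}_L\big)=\int\psi(A^{(1)})\cdots\psi(A^{(k)})\,d\mathsf P(\psi).
\end{equation}
\end{enumerate}

The pure phases are expected to be labelled by the direction of the magnetization and by nothing else.
Bj\"ornberg, Fr\"ohlich and Ueltschi \cite[\S\S1, 2.1]{BFU} state this expectation and support it by a computation on the complete graph.
They point out that the extremality of the states selected by a vanishing field, and even the existence of the limits defining them, were unproved.
The analogous classification is due to Bodineau and Raoufi for Ising ferromagnets \cite{Bodineau,Raoufi}.
Fr\"ohlich and Pfister obtained it for the classical XY model outside a countable set of temperatures \cite{FP}.
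Those proofs rest on correlation inequalities which are not available for the quantum Heisenberg model, cf.\ \cite{HS}.

The closest results are two recent preprints on the nearest-neighbour model at sufficiently low temperature.
In \cite{OA1} it is shown that $m_*>0$ for $d\geq3$.
In \cite{OA2} it is shown, for $d=3$, that every ergodic equilibrium state has magnetization of length $m_*$, and that the magnetization of the torus is asymptotically uniform on the sphere of that radius.
These theorems constrain the magnetization of a phase, but do not determine the phase itself.

Two kinds of coexistence have to be excluded, and they need different arguments.
\begin{enumerate}
\item
\emph{Phases whose magnetizations have different lengths}, as at a first order transition.
As in \cite{OA2}, we penalize the square of a block magnetization and use Lee--Yang analyticity in the field.
The penalty is antiferromagnetic, so the Lee--Yang theorem does not apply to it.
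In \cite{OA2} this is overcome by a replica argument resting on a low temperature estimate.
We show instead that modulating one ferromagnetic coupling in imaginary time moves an antiferromagnetic bond one step further through the lattice.
This works at any temperature.
The mechanism is a double commutator of the kind used in control theory \cite{Sussmann}.

\item
\emph{Different phases with the same magnetization}, as with a hidden order parameter.
Cutting the loops of T\'oth's representation at finitely many points produces negatively associated variables.
This consequence of \cite{BBL} was first exploited for the Heisenberg model in \cite{OA1}.
We deduce from it that the total influence of a local event in a field $h$ is $O(1/h)$.
An entropy argument then shows that a perturbation much weaker than $h$ cannot select another phase.
\end{enumerate}
The proof of the classification uses no result of \cite{OA1,OA2}.

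Section~\ref{Sec: loops} sets up the loop representation.
It contains the correlation inequality (Proposition~\ref{Prop: cuts}) and a way of testing an arbitrary equilibrium state against positive loop weights (Proposition~\ref{Prop: selection}).
In Section~\ref{Sec: classification} the two kinds of coexistence are excluded in turn, and the results are then combined.
Appendix~\ref{App: stability} proves the facts about stable polynomials that we need.
The following statement summarizes Theorems~\ref{Thm: classification} and~\ref{Thm: classical limit}.

\begin{theorem}[main results]
For all $d$, $s$, $J$ and $\beta$ as above, the pure phases are the rotations $\omega_\bn$, $\bn\in\mathbb S^2$, of a single state, and $\omega_\bn(\bS_0)=m_*\bn$.
They all coincide if $m_*=0$.
Every translation invariant or periodic KMS state is a mixture of them.

In a field $h_L\bn$ with $h_L\to0$ and $Lh_L\to\infty$, the classical limit of the Gibbs states is the point mass at $\omega_\bn$.
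In zero field the Gibbs states converge locally to the uniform mixture of the $\omega_\bn$.
Their classical limit is the uniform measure on the pure phases if and only if $\rho_{L,0}(\overline\bS_L^{\,2})\to m_*^2$.
\end{theorem}

\section{Equilibrium states and loop measures}\label{Sec: loops}

\subsection{General properties of equilibrium states}

We work on the quasi-local algebra with one-site algebra $B=M_{2s+1}(\mathbb C)$.
Rotations act by automorphisms $\alpha_g$, $g\in SU(2)$, and an observable fixed by all of them is called \textbf{isotropic}.
We write $\bm(\omega)=\omega(\bS_0)$ and $\overline\bS_X=|X|^{-1}\sum_{x\in X}\bS_x$, and we set
\[
\cF=\{\omega\in\cE\mid m^3(\omega)=m_*\}.
\]

\begin{remark}\label{Rmk: standard}
The following facts are standard \cite[\S\S4.3, 5.3, 6.2]{BR}, \cite{Israel}.
They hold equally for two non-interacting copies of the model.
\begin{enumerate}[(i)]
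\item
$\cE$ consists of the translation invariant states which maximize the mean entropy minus $\beta$ times the mean energy, and the maximum is $p(0)$.
A probability measure on translation invariant states whose barycentre is in $\cE$ is carried by $\cE$.
The elements of $\cE$ give the tangents to the pressure.
Hence $|\bm(\omega)|\leq m_*$ on $\cE$, and $\cF$ is a non-empty compact face of $\cE$.
If $\omega$ is ergodic, then $\omega(\overline\bS_X^{\,2})\to|\bm(\omega)|^2$ along growing cubes.
\item
Every KMS state $\omega$ is the barycentre of a unique probability measure $\varkappa_\omega$ on the factor KMS states.
A factor state $\varphi$ satisfies $\varphi(A\gamma_xA')-\varphi(A)\varphi(\gamma_xA')\to0$ as $x\to\infty$.
\item
Weak-$*$ limit points of torus Gibbs states, or of translation invariant KMS states, in fields tending to zero belong to $\cE$.
Moreover $|N^{-1}\log Z_L(h)-p(h)|\leq C/L$ uniformly in $h$.
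\end{enumerate}
\end{remark}

For $h\geq0$ we fix a limit point $\omega_h$ of $\rho_{L,h}$ along $L=k!$.
We also fix a sequence $h_j\downarrow0$ along which $\omega_{h_j}$ converges, and call the limit $\omega_+$.
By convexity $m^3(\omega_h)\geq m_*$ for $h>0$, so $\omega_+\in\cF$.

\subsection{Loop measures and a correlation inequality}

We use the representation of T\'oth \cite{Toth}, extended to higher spin by Nachtergaele \cite{Nachtergaele}.
It will be applied to $r\in\{1,2\}$ non-interacting copies of the model.

Replace each spin by $2s$ spins $\frac12$, called \textbf{slots}.
The original Hilbert space is the range of the product $\Pi$ of the symmetrizers over the slots of each spin.
The transposition of two slots is $T_{uv}=2\,\mathbf s_u\cdot\mathbf s_v+\frac12$.
Two slots of the same copy, over sites $x,y$ with $J(x-y)>0$, form an \textbf{edge} $e$ of strength $J_e=\beta J(x-y)/2$.
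Then $-\beta$ times the Hamiltonian is the restriction of
\[
K=\sum_eJ_e(T_e-I),
\]
which commutes with $\Pi$.
A \textbf{lift} of a local observable $A$ is an operator $\hat A$ on the slots over its support which commutes with $\Pi$ and restricts to $A$.
Extension by zero is one such lift.

A \textbf{configuration} $b$ consists of a permutation of the slots of each spin, placed at time $0$, and of finitely many \textbf{bridges} $(\{u,v\},t)$ with $0<t<1$.
Bridges which share a slot have different times.
Following the slots forward in periodic time, and crossing every bridge that is met, we obtain loops $\Gamma$ of length $|\Gamma|$.
Let $\pi(b)$ be the time-ordered product of all the permutations in $b$, and let $M=\sum_us^3_u$.
The weight of $b$ is
\[
W_h(b)=\Tr\big(\pi(b)e^{hM}\big)=\prod_\Gamma2\cosh(h|\Gamma|/2).
\]
It is a sum over colourings of the loops, a loop being \emph{up} or \emph{down} with weight $e^{\pm h|\Gamma|/2}$.
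A new bridge splits one loop or merges two, so for real $h$
\begin{equation}\label{Eq: one bridge}
\tfrac12\leq W_h(b\cup\{\text{bridge}\})/W_h(b)\leq2 .
\end{equation}

Given a finite positive measure $\QQ\neq0$ on configurations, let $\mu^\QQ_h=W_h\QQ/\QQ(W_h)$.
We denote by $\langle A_1(t_1)\cdots A_k(t_k)\rangle$ the $\QQ$-integral of the trace with $A_i$ inserted at time $t_i$, divided by $\QQ(W_h)$.
Here the field acts at a constant rate in time, and $\langle A\rangle$ stands for $\langle A(\frac12)\rangle$.
If the $A_i$ are permutations made of $j$ transpositions in total, then \eqref{Eq: one bridge} gives
\begin{equation}\label{Eq: a priori}
2^{-j}\leq\langle A_1(t_1)\cdots A_k(t_k)\rangle\leq2^j .
\end{equation}

Let $\PP$ be the law under which the permutations at time $0$ are uniform and the bridges on each edge $e$ form a Poisson process of intensity $J_e$, all independently.
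The $\PP$-mean of $\pi(b)$ is $e^K\Pi$.
Therefore $\PP(W_h)=Z_L(h)^r$, and $\langle\hat A\rangle=\rho_{L,h}^{\otimes r}(A)$ when $\QQ=\PP$.

\begin{definition}
A measure $\QQ$ is \textbf{ferromagnetic} if it is a positive multiple of the law of a configuration made of the following independent pieces: uniform permutations at time $0$; Poisson bridges with non-negative, piecewise constant intensities; and finitely many bridges at fixed positions, each present with a prescribed probability, possibly $1$.
\end{definition}

A \textbf{cut} is a point $p=(u,t)$, $0<t<1$, which almost surely is not an endpoint of a bridge.
A set of $k$ cuts divides the loops that it meets into $k$ arcs.
We colour the arcs and the remaining loops separately, giving weight $e^{\pm hl/2}$ to a piece of length $l$.
Let $\xi_p$ be the indicator that the arc leaving $p$ is down, and $\eta_p$ the indicator that the arc arriving at $p$ is up.
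Each arc is up or down, so $\sum_p(\xi_p+\eta_p)=k$.

Summing over colourings and integrating against $\QQ$ gives a finite measure $\cN$ for these $2k$ variables.
Its atoms are the integrated traces with a matrix unit inserted at each cut.
Thus inserting at the cuts a matrix unit, a transposition or the identity amounts to integrating an indicator function against $\cN$.

\begin{lemma}\label{Lem: stability}
Let $\QQ$ be ferromagnetic and $Z(h)=\QQ(W_h)$.
\begin{enumerate}[(i)]
\item
If $\Re h>0$, then $Z(h)\neq0$ and $\Re(Z'(h)/Z(h))\geq0$.
\item
If $h\geq0$, the probability measure $\cN/\cN(1)$ is negatively associated.
That is, increasing functions of disjoint sets of variables have non-positive covariance.
\end{enumerate}
\end{lemma}

Part (i) is the Lee--Yang theorem of Asano and Suzuki--Fisher \cite{Asano,SF}.
Both parts are proved in Appendix~\ref{App: stability}.

For two points on the same loop, let $l(p,q)$ be the length of the arc from $p$ to $q$.
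We define
\[
G(p,q)=\mu^\QQ_h\Big(\mathbf 1_{\{p,q\text{ on the same loop}\}}\big(e^{-hl(p,q)}+e^{-hl(q,p)}\big)\Big).
\]
Let $dq$ be counting measure on slots times Lebesgue measure on time.
Loops are traversed at unit speed, so
\begin{equation}\label{Eq: Ward}
\int G(p,q)\,dq\leq2/h .
\end{equation}

\begin{proposition}\label{Prop: cuts}
Let $\QQ$ be ferromagnetic, $h\geq0$ and $Z=\QQ(W_h)$.
Let $P,P'$ be disjoint sets of cuts with $k$ points in total.
Let $f,f'$ be indicator functions of the variables at $P$ and at $P'$, and let $f_0,f_0'$ be the indicators which insert the identity there.
Then
\begin{equation}\label{Eq: cuts}
\big|\cN(ff')\,Z-\cN(ff_0')\,\cN(f_0f')\big|\leq16^kZ^2\sum_{p\in P}\sum_{q\in P'}G(p,q).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Xi=\sum_{p\in P}(\xi_p+\eta_p)$, and let $\Xi'=k-\Xi$ be the same sum over $P'$.
The functions $\Xi\pm f$ and $\Xi'\pm f'$ are increasing.
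Following Newman \cite{Newman}, we add the negative association inequalities for the pairs $(\Xi+f,\Xi'\pm f')$ and $(\Xi-f,\Xi'\mp f')$.
This gives
\[
|\operatorname{Cov}(f,f')|\leq-\operatorname{Cov}(\Xi,\Xi')=\operatorname{Var}\Xi .
\]
The same bound holds with $f_0$ in place of $f$, or $f_0'$ in place of $f'$, or both.
Since $Z=\cN(f_0f_0')$, the left-hand side of \eqref{Eq: cuts} is at most $4\cN(1)^2\operatorname{Var}\Xi$.

Now $\Xi-|P|$ is the number of down arcs from $P$ to $P'$ minus the number of down arcs from $P'$ to $P$.
If $D\leq k$ is the sum of these two numbers, then $\operatorname{Var}\Xi\leq k\,\cN(D)/\cN(1)$.
For a fixed configuration $b$ the colourings have total weight at most $2^kW_h(b)$, and an arc of length $l$ is down with probability at most $e^{-hl}$.
Hence $\cN(1)\leq2^kZ$ and $\cN(D)\leq2^kZ\sum_{p,q}G(p,q)$.
The claim follows because $4k\,4^k\leq16^k$.
\end{proof}

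\subsection{Selection of an equilibrium state by loop weights}

An arbitrary KMS state is not known in advance to have a positive loop representation.
Moreover, the perturbations which distinguish two states need not preserve positivity.
We deal with both problems by absorbing the signs of a perturbation into the bridges which are already present.

\begin{definition}
Let $R$ be the range of $J$ in the maximum norm, and let $\ell\geq4R+2$ divide $L$.
We partition the torus into $n=(L/\ell)^d$ cubes $c$ of side $\ell$, called \textbf{cells}.
The \textbf{core} $X$ of a cell is the concentric cube of side $\ell-4R$.
We write $b_c$ for the set of bridges with an endpoint in the core of $c$.
A \textbf{background} for $c$ is a finite positive measure $\QQ\neq0$ under which the bridges with an endpoint in $c$ have the same law as under $\PP$, and are independent of the rest of the configuration.
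\end{definition}

The edges inside a core connect all the slots of each copy.
Their transpositions therefore generate the product $\mathfrak S_X$ of the $r$ symmetric groups of these slots.
From now on $L\to\infty$ through multiples of $\ell$.
Constants $C$ may depend on the model, on $\ell$, and on the auxiliary objects fixed in each argument.
They never depend on $L$, $h$, $\lambda$ or the background.

\begin{proposition}\label{Prop: selection}
Let $V=V^*$ be an observable of the $r$ copies, supported in a core, with a lift $\hat V$ in the linear span of $\mathfrak S_X$.
For each $\varepsilon>0$ there is a bounded real function $\Phi_c$ of $b_c$, the same in every cell up to translation, with the following properties.
\begin{enumerate}[(i)]
\item
For every background for $c$ and all $h\geq0$, $\;|\mu^\QQ_h(\Phi_c)-\Re\langle\hat V_c\rangle|\leq\varepsilon$, where $\hat V_c$ is the translate of $\hat V$ to $c$.
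\item
Set $\Psi_L(\lambda,h)=\log\PP\big(W_h\,e^{\lambda\sum_c\Phi_c}\big)$.
Let $\psi$ be an equilibrium state of the $r$ copies, and let $m$ be the sum of the third components of their magnetizations.
Then, for $h\geq0$ and small $\lambda>0$,
\begin{equation}\label{Eq: selection}
\liminf_{L\to\infty}\frac{\Psi_L(\lambda,h)-\Psi_L(0,0)}{n}\geq\lambda\psi(V)+h\ell^dm-C\lambda^2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\hat V=\sum_{\pi\in\mathfrak S_X}v(\pi)\pi$ with complex coefficients.
Put $\|v\|=\sum_\pi|v(\pi)|2^{j(\pi)}$, where $j(\pi)$ is the least number of transpositions with product $\pi$.
Fix a small $\tau>0$.
Let $Q_c$ be the event that no bridge joins the core to its complement during $(\frac12,\frac12+\tau)$.
Let $\sigma_c$ be the time-ordered product of the bridges inside the core during this interval.
Its law $q$ under $\PP$ is strictly positive on $\mathfrak S_X$.
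We define
\[
F(\sigma)=\sum_\pi v(\pi)\frac{q(\sigma\pi^{-1})}{q(\sigma)},\qquad
\Phi_c=\begin{cases}\Re F(\sigma_c)&\text{on }Q_c,\\ \|v\|&\text{otherwise.}\end{cases}
\]
On $Q_c$ the weight depends on these inner bridges only through $\sigma_c$, and inserting $\pi$ at time $\frac12$ replaces $\sigma_c$ by $\sigma_c\pi$.
So on $Q_c$, after averaging over the inner bridges, inserting $\hat V_c$ is the same as multiplying by $F(\sigma_c)$.
Off $Q_c$, inserting $\hat V_c$ gives a term of modulus at most $\|v\|W_h(b)$, by \eqref{Eq: one bridge}.

\step{(i)}
The difference is at most $2\|v\|\,\mu^\QQ_h(Q_c\text{ fails})$.
By \eqref{Eq: one bridge} and Mecke's formula for Poisson processes, the mean number of bridges on an edge $e$ during the interval is at most $2\tau J_e$.
It suffices to take $\tau$ small.

\step{(ii)}
Let $Y$ be the partition function of the $r$ copies in the field $h$, with the positive operator $\prod_c(I+\lambda V_c)$ inserted in the trace.
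Represent $Y$ by loops, with the insertion at time $\frac12$, and split the integral according to which of the events $Q_c$ occur.
In the cells where $Q_c$ occurs, replace the insertion by the factor $1+\lambda F(\sigma_c)$.
Then take absolute values, which bounds each remaining insertion by $1+\lambda\|v\|$.
Since $|1+z|\leq e^{\Re z+|z|^2/2}$, we obtain
\[
\log Y\leq\Psi_L(\lambda,h)+Cn\lambda^2 .
\]
By the Golden--Thompson inequality, $Y$ is at least the partition function with $\sum_c\log(I+\lambda V_c)$ added to the exponent.
Apply the finite volume variational principle to the latter, taking as trial state the restriction of $\psi$ to a cube of side $L$.
Remark~\ref{Rmk: standard}(i) gives
\[
\log Y\geq N\big(rp(0)+hm\big)+n\big(\lambda\psi(V)-C\lambda^2\big)-o(N).
\]
Together the two bounds prove \eqref{Eq: selection}.
\end{proof}

\section{Classification of the equilibrium states}\label{Sec: classification}

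In Section~\ref{Sec: length} we show that all ergodic equilibrium states have magnetization of length $m_*$.
In Section~\ref{Sec: uniqueness} we show that a state of maximal magnetization is determined on isotropic observables, also for two copies of the model.
Section~\ref{Sec: phases} derives the classification and the classical limit from these two facts.

\subsection{The length of the magnetization}\label{Sec: length}

In this section $r=1$.
We first identify perturbations which can be imitated, to first order, without leaving the class of ferromagnetic measures.

\begin{definition}
A \textbf{defect} $\mathsf D$ in a cell $c$ transforms a background $\QQ$ into a measure $\QQ^{\mathsf D}$ by any combination of three operations:
multiplying by a positive constant;
replacing the intensity on one edge in $c$ by a non-negative, piecewise constant function of time;
and inserting $I+aT_f$ at time $\frac12$, where $a\geq0$ and $f$ is any pair of slots in $c$.
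We set $\langle\mathsf D\rangle=\QQ^{\mathsf D}(W_h)/\QQ(W_h)$.

Let $\cC$ be the set of real linear combinations $V$ of permutations of the slots of $c$ with the following property.
For every $\varepsilon>0$ there are finitely many defects $\mathsf D_i$ and numbers $w_i\geq0$ such that
\begin{equation}\label{Eq: cone}
\Big|\sum_iw_i\log\langle\mathsf D_i\rangle-\langle V\rangle\Big|\leq\varepsilon
\end{equation}
for all $L$, all $h\geq0$ and all backgrounds for $c$.
\end{definition}

Clearly $\cC$ is a convex cone which contains $\pm I$.
Placing defects in different cells turns $\PP$ into a ferromagnetic measure.
Nevertheless, $\cC$ contains antiferromagnetic couplings of arbitrary length.

\begin{lemma}\label{Lem: cone}
For any two distinct slots $u,v$ of the core, $-T_{uv}\in\cC$.
\end{lemma}

\begin{proof}
All estimates are uniform in $L$, $h$ and the background.
Condition on the part of the configuration which does not consist of bridges touching $c$.
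Averaging over those bridges gives an evolution generated by the terms of $K$ which touch $c$.
During $(0,1)$ it is interrupted only by transpositions which commute with all operators supported in $c$.
This has two consequences.
\begin{enumerate}[(a)]
\item
If $A$ is a combination of permutations supported in $c$, differentiating a correlation with respect to the time of $A$ replaces $A$ by $[A,K]$.
By \eqref{Eq: a priori}, the correlation is Lipschitz in that time while the order of the insertions is unchanged.
\item
Adding a combination $D(t)$ of such permutations to the generator produces a Dyson series of time-ordered correlations of $D$.
Its terms are bounded by \eqref{Eq: a priori}.
\end{enumerate}

\step{Elementary defects}
For any pair $f$ of slots in $c$ we have $\log\langle I+aT_f\rangle=a\langle T_f\rangle+O(a^2)$, so $T_f\in\cC$.
Switching off an edge $e$ in $c$ for $|t-\frac12|<\tau$ gives $\log\langle\mathsf D\rangle=-2\tau J_e\langle T_e-I\rangle+O(\tau^2)$, so $-T_e\in\cC$.
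For an edge $e$ of the core set
\[
K_1=[K,T_e],\qquad K_2=K-T_eKT_e=\sum_{e'\cap e\neq\emptyset}J_{e'}(T_{e'}-T_eT_{e'}T_e).
\]
Each $T_eT_{e'}T_e$ is a transposition, hence $-K_2\in\cC$.
The operators $K_1$, $K_2$ and $[K_2,K]$ are supported in $c$.

\step{Modulated coupling}
We argue by induction on the distance between the two slots in the graph of the core.
Let $e=\{u,u'\}$ be an edge of the core, let $v\notin e$, and put $f=\{u,v\}$ and $f'=\{u',v\}$.
Then $T_eT_fT_e=T_{f'}$.
It suffices to prove that $-T_f\in\cC$ implies $-T_{f'}\in\cC$.

Choose an even, continuous, piecewise linear function $\vartheta$, supported in $[-1,1]$, with $\int\vartheta=0$, $\vartheta(0)\neq0$ and $|\vartheta'|\leq J_e$.
For small $\tau>0$ put
\[
\theta(t)=\tau\,\vartheta\big((t-\tfrac12)/\tau\big),\qquad\theta_0=\theta(\tfrac12),\qquad a=\tau^{5/2}.
\]
The defect $\mathsf D_\pm$ gives $e$ the intensity $J_e\pm\theta'(t)\geq0$ and inserts $I+aT_f$ at time $\frac12$.
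We remove the modulation by conjugating the evolution with $e^{\pm\theta(t)T_e}$.
Since $T_e^2=I$,
\[
e^{\mp\theta T_e}Ae^{\pm\theta T_e}=A\pm\sinh\theta\cosh\theta\,[A,T_e]+\sinh^2\theta\,(A-T_eAT_e).
\]
Thus $\langle\mathsf D_\pm\rangle$ is obtained by adding $D_\pm(t)$ to the generator and inserting $I+aA_\pm$ at time $\frac12$, where
\begin{align*}
D_\pm(t)&=\pm\sinh\theta(t)\cosh\theta(t)\,K_1+\sinh^2\theta(t)\,K_2,\\
A_\pm&=T_f\pm\sinh\theta_0\cosh\theta_0\,[T_f,T_e]+\sinh^2\theta_0\,(T_f-T_{f'}).
\end{align*}
Write $\langle\mathsf D_\pm\rangle=1+x_\pm+ay_\pm$, where $1+x_\pm$ is the Dyson series without insertion and $y_\pm$ is the series with $A_\pm$ inserted.
Since $D_\pm=O(\tau)$ on an interval of length $2\tau$, the term of order $k$ of either series is $O(\tau^{2k})$.

By (a) and $\int\theta=0$ we have $\int\theta(t)\langle K_1(t)\rangle dt=O(\tau^3)$.
Hence $x_\pm=O(\tau^3)$.
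Averaging over the sign,
\[
\frac{x_++x_-}{2}=\int\theta(t)^2\langle K_2(t)\rangle\,dt+\iint_{t<t'}\theta(t)\theta(t')\langle K_1(t)K_1(t')\rangle\,dt\,dt'+O(\tau^5).
\]
By (a), the function $\langle K_2(t)\rangle$ has a Lipschitz derivative.
As $\theta^2$ is symmetric about $\frac12$, the first integral equals $\langle K_2\rangle\int\theta^2+O(\tau^5)$.
The second equals $\frac12(\int\theta)^2\langle K_1^2\rangle+O(\tau^5)=O(\tau^5)$.

In $y_++y_-$ the contributions which are odd in the sign cancel.
The even part of the first order term is $O(\tau^3)$, so
\[
\frac{y_++y_-}{2}=\langle T_f\rangle+\theta_0^2\langle T_f-T_{f'}\rangle+O(\tau^3).
\]
Finally $x_\pm+ay_\pm=O(\tau^{5/2})$, so taking logarithms produces an error $O(\tau^5)$.
We arrive at
\[
-a\theta_0^2\langle T_{f'}\rangle=\frac{\log\langle\mathsf D_+\rangle+\log\langle\mathsf D_-\rangle}{2}+\langle-K_2\rangle\int\theta^2+a(1+\theta_0^2)\langle-T_f\rangle+O(\tau^5).
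\]
Divide by $a\theta_0^2=\vartheta(0)^2\tau^{9/2}$ and choose $\tau$ so that the error $O(\tau^{1/2})$ is below $\varepsilon/2$.
For this $\tau$ the terms containing $-K_2$ and $-T_f$ can be approximated as in \eqref{Eq: cone} to within $\varepsilon/2$.
This proves $-T_{f'}\in\cC$.
\end{proof}

\begin{proposition}\label{Prop: length}
Every ergodic state $\omega\in\cE$ satisfies $|\bm(\omega)|=m_*$.
\end{proposition}

\begin{proof}
Let $V=-\overline\bS_X^{\,2}$.
Replacing each spin by the sum of its slots gives a lift $\hat V$ which, up to a constant, is a combination of transpositions with negative coefficients.
By Lemma~\ref{Lem: cone}, $\hat V\in\cC$.
Take $\varepsilon=1/\ell$, and fix $\mathsf D_i,w_i$ as in \eqref{Eq: cone} and $\Phi_c$ as in Proposition~\ref{Prop: selection}.

\step{An analytic function}
Let $\lambda>0$ be small.
Independently in each cell, place the defect $\mathsf D_i$ with probability $\lambda w_i$, and otherwise no defect.
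Let $\Theta_L(\lambda,h)$ be the mean of the logarithm of the resulting partition function.

We pass from $\Psi_L$ to $\Theta_L$ by replacing the factor $e^{\lambda\Phi_c}$ with a random defect, one cell at a time.
At each stage the other cells provide a background for $c$.
The change is the mean of
\[
\lambda\sum_iw_i\log\langle\mathsf D_i\rangle-\log\mu^\QQ_h(e^{\lambda\Phi_c}),
\]
which is at most $2\varepsilon\lambda+C\lambda^2$ in modulus.
Therefore
\begin{equation}\label{Eq: replacement}
|\Theta_L(\lambda,h)-\Psi_L(\lambda,h)|\leq n(2\varepsilon\lambda+C\lambda^2).
\end{equation}
For $y\geq0$ define
\[
g_{\ell,\lambda,L}(y)=\frac{\Theta_L(\lambda,\lambda y\ell^{-d})-\log Z_L(0)}{n\lambda}.
\]
Its derivative takes values in $[0,s]$.
By Lemma~\ref{Lem: stability}(i), this derivative extends holomorphically to $\Re y>0$, with non-negative real part.
Such derivatives form a normal family, and the bounds below control the values of $g_{\ell,\lambda,L}$.
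We take subsequential limits as $L\to\infty$, then $\lambda\to0$, then $\ell\to\infty$.
The result is a function $g$ which is continuous on $[0,\infty)$ and real analytic on $(0,\infty)$.

\step{Lower bound}
Equations \eqref{Eq: selection} and \eqref{Eq: replacement} show that every ergodic $\omega\in\cE$ satisfies
\begin{equation}\label{Eq: lower}
g(y)\geq y\,m^3(\omega)-|\bm(\omega)|^2,\qquad y\geq0 .
\end{equation}

\step{Upper bound}
Let $h=\lambda y\ell^{-d}$, let $\nu$ be the normalization of $W_he^{\lambda\sum_c\Phi_c}\PP$, and set $\overline m=N^{-1}\partial_h\Psi_L(\lambda,h)$.
All cells are equivalent, so
\[
\frac1n\frac{d}{d\lambda}\Psi_L(\lambda,\lambda y\ell^{-d})=\nu(\Phi_c)+y\overline m .
\]
Moreover, $\overline m$ is the mean magnetization per site of the coloured loops in one cell at time $\frac12$.
Removing the factor $e^{\lambda\Phi_c}$ changes $\nu$ by a density $1+O(\lambda)$ and yields a background for $c$.
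In this background
\[
\langle\overline\bS_X^{\,2}\rangle\geq\big\langle(\overline S{}^3_X)^2\big\rangle\geq\big\langle\overline S{}^3_X\big\rangle^2 .
\]
The first inequality holds because the transverse part has non-negative matrix entries, and the second is Jensen's inequality for the colouring.
Proposition~\ref{Prop: selection}(i) now gives
\[
\nu(\Phi_c)\leq-\overline m^2+\varepsilon+4s^2(1-|X|\ell^{-d})+C\lambda .
\]
The function $\Psi_L(\lambda,\cdot)$ is convex and lies within $Cn\lambda$ of $\log Z_L$.
So for every $\delta>0$
\[
\overline m\leq\frac{\log Z_L(h+\delta)-\log Z_L(0)+2Cn\lambda}{N\delta}.
\]
The right-hand side increases with $\lambda$, and tends to $m_*$ as $L\to\infty$, $\lambda\to0$ and $\delta\to0$ in this order.
We also have $y\overline m-\overline m^2\leq(y-2m_*)\overline m+m_*^2$.
Integrating in $\lambda$ and using \eqref{Eq: replacement}, we conclude that
\begin{equation}\label{Eq: upper}
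g(y)\leq ym_*-m_*^2,\qquad y\geq2m_* .
\end{equation}

\step{Conclusion}
Apply \eqref{Eq: lower} to an extreme point of $\cF$, which is ergodic and has $\bm=m_*\mathbf e_3$.
It shows that equality holds in \eqref{Eq: upper}.
By analyticity $g(y)=ym_*-m_*^2$ for all $y\geq0$.
At $y=0$, inequality \eqref{Eq: lower} becomes $|\bm(\omega)|\geq m_*$.
The opposite inequality is in Remark~\ref{Rmk: standard}(i).
\end{proof}

\subsection{States of maximal magnetization}\label{Sec: uniqueness}

The next lemma says that a perturbation of strength $\lambda\ll h$ acts on the pressure linearly.
Its proof combines the chain rule for relative entropy, as in Marton's method \cite{Marton}, with conditioning on a sparse random set, as in \cite{RT}.

\begin{lemma}\label{Lem: linear response}
Let $\Phi_c$ be the translates of a bounded real function of $b_c$, and let $\mu=\mu^\PP_h$.
For $0<\lambda\leq h\leq1$,
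\[
\log\mu\big(e^{\lambda\sum_c\Phi_c}\big)\leq n\lambda\big(\mu(\Phi_c)+C(\lambda/h)^{1/3}\big).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the normalization of $e^{\lambda\sum_c\Phi_c}\mu$.
Under $\mu$ or $\nu$, consider the law of $b_c$ given the rest of the configuration.
By \eqref{Eq: one bridge}, it has density at most $C2^{|b_c|}$ with respect to the Poisson law, and it gives probability at least $1/C$ to $b_c=\emptyset$.
In particular all exponential moments of $|b_c|$ are uniformly bounded.

\step{Influence of one cell}
Condition $\mu$ on arbitrary values of the bridges in some family of cores, and call the result $\tilde\mu$.
Let $c\neq c'$ be two cells outside this family.
Let $Z(a,a')$ be the partition function with the further prescriptions $b_c=a$ and $b_{c'}=a'$.

The measure defining $Z(\emptyset,\emptyset)$ is ferromagnetic.
Apply Proposition~\ref{Prop: cuts} to it, with cuts $P$ and $P'$ at the endpoints of the bridges in $a$ and $a'$, and with $f,f'$ inserting these bridges.
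Divide by $Z(a,\emptyset)Z(\emptyset,\emptyset)\geq2^{-|a|}Z(\emptyset,\emptyset)^2$ to get
\[
\bigg|\frac{Z(a,a')}{Z(a,\emptyset)}-\frac{Z(\emptyset,a')}{Z(\emptyset,\emptyset)}\bigg|\leq C^{1+|a|+|a'|}\sum_{p\in P}\sum_{q\in P'}G_c(p,q).
\]
Here $G_c$ is computed in $\tilde\mu(\,\cdot\mid b_c=\emptyset)$.
We have dropped the conditioning on $b_{c'}=\emptyset$ at the price of a constant factor, so $G_c$ does not depend on $c'$.

The two quotients are unnormalized Poisson densities of $b_{c'}$, given $b_c=a$ and given $b_c=\emptyset$.
Both equal $1$ at $a'=\emptyset$, so their total masses are at least $1/C$.
Integrating over $a'$ with Mecke's formula,
\[
\big|\tilde\mu(\Phi_{c'}\mid b_c=a)-\tilde\mu(\Phi_{c'}\mid b_c=\emptyset)\big|\leq C^{1+|a|}\sum_{p\in P}\int_{q\text{ over }c'}G_c(p,q)\,dq .
\]
We sum over the unconditioned cells $c'\neq c$ and use \eqref{Eq: Ward}.
Averaging the resulting bound over $a$ allows us to replace the second term by $\tilde\mu(\Phi_{c'})$.
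Hence
\begin{equation}\label{Eq: influence}
\sum_{c'}\big|\tilde\mu(\Phi_{c'}\mid b_c=a)-\tilde\mu(\Phi_{c'})\big|\leq C^{1+|a|}/h .
\end{equation}

\step{Revealing the cells}
Sample $b$ from $\nu$ and, independently, a uniform ordering $c_1,\ldots,c_n$ of the cells.
Set
\[
\phi_k=\mathbb E\,\mu\big(\Phi_{c_{k+1}}\mid b_{c_1},\ldots,b_{c_k}\big),\qquad\text{so that}\quad\phi_0=\mu(\Phi_c).
\]
In this definition $c_{k+1}$ may be replaced by $c_{k+2}$, which is uniform among $n-k-1$ cells given $c_1,\ldots,c_{k+1}$.
Therefore \eqref{Eq: influence} and the moment bounds give $|\phi_{k+1}-\phi_k|\leq C/(h(n-k-1))$.
With $\delta=\frac14h^{2/3}\lambda^{1/3}\leq\frac14$ it follows that
\[
|\phi_k-\mu(\Phi_c)|\leq C\delta/h\qquad\text{for }0\leq k<\delta n .
\]
On the other hand, the relative entropy of $\nu$ with respect to $\mu$ satisfies
\[
0\leq S(\nu|\mu)=n\lambda\,\nu(\Phi_c)-\log\mu\big(e^{\lambda\sum_c\Phi_c}\big)\leq Cn\lambda .
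\]
The chain rule along the random ordering, with Pinsker's and Jensen's inequalities, yields
\[
\sum_{0\leq k<\delta n}\big(\nu(\Phi_c)-\phi_k\big)^2\leq2\|\Phi_c\|_\infty^2\,S(\nu|\mu).
\]
So some $k<\delta n$ has $|\nu(\Phi_c)-\phi_k|\leq C\sqrt{\lambda/\delta}$.
By the choice of $\delta$, this gives $|\nu(\Phi_c)-\mu(\Phi_c)|\leq C(\lambda/h)^{1/3}$.
The claim now follows from $S(\nu|\mu)\geq0$.
\end{proof}

\begin{proposition}\label{Prop: uniqueness}
Let $\psi$ be an equilibrium state of two non-interacting copies whose marginals both lie in $\cF$.
Then $\psi(A\otimes A')=\omega_+(A)\,\omega_+(A')$ for all isotropic local observables $A,A'$.
\end{proposition}

\begin{proof}
We may assume that $A$ and $A'$ are self-adjoint and supported in a core.
Their extensions by zero commute with $SU(2)$.
By Schur--Weyl duality, $V=A\otimes A'$ then has a lift in the span of $\mathfrak S_X$.
Fix $\varepsilon>0$ and combine Proposition~\ref{Prop: selection}, for $r=2$, with Lemma~\ref{Lem: linear response}.
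Letting $L\to\infty$ along the sequence which defines $\omega_h$, we find
\[
\lambda\psi(V)+2h\ell^dm_*-C\lambda^2\leq2\ell^d\big(p(h)-p(0)\big)+\lambda\big(\omega_h^{\otimes2}(V)+\varepsilon+C(\lambda/h)^{1/3}\big).
\]
Put $h=h_j$ and $\lambda=\kappa h_j$ with $0<\kappa<1$, divide by $\lambda$, and let $j\to\infty$.
Since $p(h)-p(0)=hm_*+o(h)$, we obtain
\[
\psi(V)\leq\omega_+^{\otimes2}(V)+\varepsilon+C\kappa^{1/3}.
\]
Now let $\kappa\to0$ and then $\varepsilon\to0$.
The same argument applies to $-V$.
\end{proof}

\subsection{The pure phases and the classical limit}\label{Sec: phases}

It remains to control the observables which are not isotropic.
Set $\omega_*=\omega_+$ if $m_*>0$, and $\omega_*=\omega_0$ if $m_*=0$.
In both cases $\omega_*\in\cF$, and $\omega_*$ is invariant under rotations about the third axis.
If $m_*=0$ it is invariant under all rotations.

\begin{lemma}\label{Lem: mixing}
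For all local $A,A'$, the averages of $|\omega_*(A\gamma_xA')-\omega_*(A)\omega_*(A')|$ over $x\in\{-k,\ldots,k\}^d$ tend to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
Take $r=1$, $\QQ=\PP$, $h\geq0$, and cuts $p=(u,\frac12)$ and $q=(v,\frac12)$.
Inserting $s_u^-s_v^+$ forces $p$ and $q$ to lie on one loop $\Gamma$, with the arc from $p$ to $q$ down and the other arc up.
The weight is then multiplied by $e^{-hl(p,q)}/(1+e^{-h|\Gamma|})$.
Hence $G(p,q)\leq2\langle s_u^-s_v^++s_u^+s_v^-\rangle$.

Suppose that $A$ and $A'$ have disjoint supports $Y$ and $Y'$.
Expand their lifts in matrix units and apply Proposition~\ref{Prop: cuts}.
This gives
\begin{equation}\label{Eq: domination}
\big|\rho_{L,h}(AA')-\rho_{L,h}(A)\rho_{L,h}(A')\big|\leq C\|A\|\|A'\|\sum_{x\in Y}\sum_{y\in Y'}\rho_{L,h}\big(S^1_xS^1_y+S^2_xS^2_y\big),
\end{equation}
where $C$ depends only on $s$, $|Y|$ and $|Y'|$, and every summand is non-negative.
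The inequality passes to $\omega_*$.

Almost every ergodic component of $\omega_*$ lies in $\cF$, and so has $m^1=m^2=0$.
By the mean ergodic theorem, $\omega_*\big((\overline S{}^1_X)^2+(\overline S{}^2_X)^2\big)\to0$ along growing cubes.
The non-negative function $x\mapsto\omega_*(S^1_0S^1_x+S^2_0S^2_x)$ therefore has vanishing averages, and \eqref{Eq: domination} proves the claim.
\end{proof}

For $\bn\in\mathbb S^2$ let $\omega_\bn$ be the image of $\omega_*$ under any rotation taking $\mathbf e_3$ to $\bn$.
Then $\bm(\omega_\bn)=m_*\bn$, and $\omega_\bn$ does not depend on $\bn$ if $m_*=0$.
We write $d\bn$ for the uniform probability measure on the sphere.
We are now in a position to prove the classification.

\begin{theorem}\label{Thm: classification}
The following holds for all $d$, $s$, $J$ and $\beta$.
\begin{enumerate}[(i)]
\item
Each $\omega_\bn$ is a translation invariant factor KMS state.
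\item
A KMS state is invariant under a subgroup of finite index of $\ZZ^d$ if and only if it equals $\int\omega_\bn\,d\varsigma(\bn)$ for a probability measure $\varsigma$ on $\mathbb S^2$.
If $m_*>0$, the measure $\varsigma$ is unique.
If $m_*=0$, there is only one such KMS state.
\item
As $L\to\infty$, the states $\rho_{L,0}$ converge on local observables to $\int\omega_\bn\,d\bn$.
As $h\downarrow0$, any translation invariant KMS states in the field $h$ converge to $\omega_{\mathbf e_3}$.
\item
All equilibrium states agree on isotropic observables.
In particular the zero-field pressure is a $C^1$ function of $\beta$.
\end{enumerate}
\end{theorem}

\begin{proof}
\step{Isotropic observables}
Let $A$ be isotropic and local.
Proposition~\ref{Prop: uniqueness}, with $\psi=\omega\otimes\omega$ and $A'=I$, gives $\omega(A)=\omega_+(A)$ for every $\omega\in\cF$.
By Proposition~\ref{Prop: length}, every ergodic state in $\cE$ can be rotated into $\cF$.
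The identity therefore extends to all of $\cE$, by the ergodic decomposition.
In particular all equilibrium states have the same energy, so the convex zero-field pressure is differentiable in $\beta$.
This proves (iv).
It also shows that
\[
\overline\omega=\int_{SU(2)}\omega\circ\alpha_g\,dg
\]
is the same state for all $\omega\in\cE$.

\step{A single orbit}
Let $\varkappa=\varkappa_{\omega_*}$ be as in Remark~\ref{Rmk: standard}(ii).
By uniqueness, $\varkappa$ is translation invariant.
So $\psi=\int\varphi\otimes\varphi\,d\varkappa(\varphi)$ is a translation invariant KMS state of two copies, with both marginals equal to $\omega_*$.
For self-adjoint, isotropic, local $A$, Proposition~\ref{Prop: uniqueness} gives
\[
\int\varphi(A)\,d\varkappa=\overline\omega(A),\qquad\int\varphi(A)^2\,d\varkappa=\overline\omega(A)^2 .
\]
By separability, almost every $\varphi$ agrees with $\overline\omega$ on all isotropic observables.
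For such a $\varphi$ we have $\overline\omega=\int\varphi\circ\alpha_g\,dg$, and this must be the decomposition of $\overline\omega$ into factor states.
Hence almost all $\varphi$ lie in one $SU(2)$-orbit $O$, which carries $\varkappa_{\overline\omega}$.
This use of uniqueness is in the spirit of \cite{AHKT}.

For any $\omega\in\cE$, the measure $\varkappa_{\overline\omega}$ is the rotation average of $\varkappa_\omega$.
Since $O$ is rotation invariant, $\varkappa_\omega(O)=1$.
The same holds if $\omega$ is a periodic KMS state, because then $\varkappa_\omega$ is dominated by a multiple of the measure of its translation average.

\step{Purity}
Let $A$ be self-adjoint and local, and put $f_x(\varphi)=\varphi(\gamma_xA)-\omega_*(A)$.
Suppose that $f_0\neq0$ in $L^2(\varkappa)$.
For $\varphi\in O$,
\[
|f_x(\varphi\circ\alpha_g)-f_x(\varphi\circ\alpha_{g'})|\leq\|\alpha_g(A)-\alpha_{g'}(A)\|.
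\]
By the Arzel\`a--Ascoli theorem, the family $\{f_x\}$ is relatively compact in $L^2(\varkappa)$.
Translations act isometrically on this space.
So finitely many translates of the set $\{x\mid\|f_x-f_0\|<\frac12\|f_0\|\}$ cover $\ZZ^d$, and this set has positive lower density.
On it $\int f_0f_x\,d\varkappa\geq\frac12\|f_0\|^2$.
However, the clustering of factor states and dominated convergence give
\[
\int f_0f_x\,d\varkappa=\omega_*(A\gamma_xA)-\omega_*(A)^2+o(1),\qquad x\to\infty .
\]
This contradicts Lemma~\ref{Lem: mixing}.
Thus $f_0=0$ for every $A$, so $\varkappa$ is the point mass at $\omega_*$ and $O=\{\omega_\bn\}$.
This proves (i) and (ii).

\step{Limits}
A limit point of $\rho_{L,0}$ is a rotation invariant element of $\cE$, hence equals $\overline\omega=\int\omega_\bn\,d\bn$.
A translation invariant KMS state in a field $h>0$ has $m^3\geq m_*$, so the limit points as $h\downarrow0$ lie in $\cF$.
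By (ii), $\cF=\{\omega_{\mathbf e_3}\}$.
This proves (iii).
\end{proof}

\begin{theorem}\label{Thm: classical limit}
Consider the classical limit in the sense of \eqref{Eq: classical limit}.
\begin{enumerate}[(i)]
\item
If $h_L\to0$ and $Lh_L\to+\infty$, the Gibbs states in the field $h_L\bn$ have as classical limit the point mass at $\omega_\bn$.
\item
For isotropic $A^{(1)},\ldots,A^{(k)}$, the left-hand side of \eqref{Eq: classical limit} for $\rho_{L,0}$ exists and equals $\prod_i\omega_{\mathbf e_3}(A^{(i)})$.
\item
Along any sequence $L\to\infty$, the classical limit of $\rho_{L,0}$ is the image of $d\bn$ under $\bn\mapsto\omega_\bn$ if and only if $\rho_{L,0}(\overline\bS_L^{\,2})\to m_*^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The algebra $[B]^\infty_\gamma$ is separable and commutative.
So every subsequence of the states under consideration has a further subsequence which converges on it, to a probability measure on its characters.
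A character $\chi$ defines the translation invariant state $A\mapsto\chi([\overline A_L])$.
This yields a measure $\mathsf P$ satisfying \eqref{Eq: classical limit} along the subsequence.
The barycentre of $\mathsf P$ is the local limit of the states, which lies in $\cE$.
By Remark~\ref{Rmk: standard}(i), $\mathsf P$ is carried by $\cE$.

In case (i) we may take $\bn=\mathbf e_3$.
Convexity and Remark~\ref{Rmk: standard}(iii) give $\rho_{L,h_L}(S^3_0)\geq m_*-C/(Lh_L)$.
Thus $\mathsf P$ is carried by $\cF=\{\omega_{\mathbf e_3}\}$.
Statement (ii) follows from Theorem~\ref{Thm: classification}(iv).

For (iii), note that $\rho_{L,0}(\overline\bS_L^{\,2})$ tends to $\int|\bm(\psi)|^2d\mathsf P(\psi)$ along the subsequence.
By Theorem~\ref{Thm: classification}(ii) and the strict convexity of the ball, a state $\psi\in\cE$ has $|\bm(\psi)|=m_*$ exactly when it is one of the $\omega_\bn$.
So the integral equals $m_*^2$ exactly when $\mathsf P$ is carried by the pure phases.
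Being rotation invariant, $\mathsf P$ is then uniform.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}[(i)]
\item
For $d\leq2$ one has $m_*=0$ \cite{MW}, so the equilibrium state is unique at every temperature.
For nearest-neighbour couplings, $d\geq3$ and large $\beta$, the theorem of \cite{OA1} gives $m_*>0$.
The pure phases then form a sphere.
\item
The condition in Theorem~\ref{Thm: classical limit}(iii) holds automatically when $m_*=0$.
For nearest-neighbour couplings, $d=3$ and large $\beta$, it is proved along even $L$ in \cite{OA2}.
In that regime the classical limit of the zero-field Gibbs states is thus the uniform measure on the sphere of pure phases, on the whole algebra $[B]^\infty_\gamma$.
\item
We do not verify this condition in general.
We also make no claim about KMS states which are not periodic, or about the continuity of $m_*$ in $\beta$.
\end{enumerate}
\end{remark}

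\appendix
\section{Stability of ferromagnetic measures}\label{App: stability}

Here we prove Lemma~\ref{Lem: stability} by the contraction method of Asano \cite{Asano}, in the half-plane form also used in \cite{OA1,OA2}.
A polynomial is \textbf{stable} if it does not vanish when all its variables lie in the open upper half-plane.
The stable polynomials, together with $0$, are closed under products, identification of variables, differentiation, setting a variable equal to $0$, and limits of bounded degree \cite[Lem.~2.4]{Wagner}.
We also use \cite[Thm.~4.9]{BBL}: a probability measure on $\{0,1\}^k$ whose generating polynomial is stable is negatively associated.

\begin{proof}[Proof of Lemma~\ref{Lem: stability}]
Label the up and down states of a slot by $0$ and $1$.
The symbol of an operator $U$ on some slots is
\[
\sum_{\epsilon,\epsilon'}\langle\epsilon'|U|\epsilon\rangle\prod_vz_v^{\epsilon_v}w_v^{1-\epsilon_v'} .
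\]
Joining an output, with variable $w$, to an input, with variable $z$, maps $c_0+c_1z+c_2w+c_3zw$ to $c_1+c_2$.
This amounts to identifying $z$ with $w$, differentiating, and evaluating at $0$.
So it sends a stable polynomial to a stable polynomial or to $0$.

A positive diagonal matrix on one slot has symbol $c_1z+c_2w$ with $c_1,c_2>0$, which is stable.
For $a\geq0$, the symbol of $I+aT_{12}$ is
\[
(z_1+w_1)(z_2+w_2)+a(z_1+w_2)(z_2+w_1).
\]
A zero in the upper half-plane would give $\zeta(z_1)=-a\zeta(z_2)$, where $\zeta(z)=(z+w_1)/(z+w_2)$.
This is impossible, because $\zeta$ maps the upper half-plane onto a disc or a point, which does not contain $0$.
The symbol of $T_{12}$ is stable as well.

By the Lie--Trotter formula, the evolution under Poisson bridges and a real field is a limit of products of such operators, up to positive factors.
A symmetrizer is the limit of $\exp(t\sum(T_{uv}-I))$ as $t\to\infty$, where the sum runs over the pairs of slots of one spin.
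Thus every piece of the evolution defined by a ferromagnetic measure has a stable symbol.

\step{(ii)}
Join all inputs and outputs except those at the cuts.
The result is the generating polynomial of $\cN$, with $z_p$ marking $\xi_p$ and $w_p$ marking $\eta_p$.
It is not zero, hence it is stable, and \cite[Thm.~4.9]{BBL} applies.

\step{(i)}
The operator $U=\QQ(\pi(b))$ commutes with $SU(2)$, so the field may be turned along the second axis.
The one-slot matrix $I-2iu\,s^2$, with $s^2$ the second spin component, has symbol $z+w+u(1-zw)$.
This is stable in $(z,w,u)$, because
\[
\Im\big((z+w)(1-\bar z\bar w)\big)=(1+|w|^2)\Im z+(1+|z|^2)\Im w>0 .
\]
Therefore $\Tr\big(U\bigotimes_v(I-2iu\,s^2_v)\big)$, which does not vanish at $u=0$, has no zeros with $\Im u>0$.
For $u=i\tanh(h/2)$ it equals $Z(h)$ divided by a power of $\cosh(h/2)$.
Hence $Z(h)\neq0$ for $\Re h>0$.

It follows that $Z(h)$ is a constant times a product of factors $e^{h/2}(1-\zeta_je^{-h})$ with $|\zeta_j|\leq1$.
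Consequently
\[
\frac{Z'(h)}{Z(h)}=\frac12\sum_j\frac{1+\zeta_je^{-h}}{1-\zeta_je^{-h}},
\]
and every term has positive real part when $\Re h>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHKT} Araki H., Haag R., Kastler D., Takesaki M., \textit{Extension of KMS states and chemical potential}, Commun. Math. Phys. 53, 97--134 (1977).

\bibitem{Asano} Asano T., \textit{Theorems on the partition functions of the Heisenberg ferromagnets}, J. Phys. Soc. Japan 29, 350--359 (1970).

\bibitem{BFU} Bj\"ornberg J. E., Fr\"ohlich J., Ueltschi D., \textit{Quantum spins and random loops on the complete graph}, Commun. Math. Phys. 375, 1629--1663 (2020).

\bibitem{Bodineau} Bodineau T., \textit{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields 135, 153--168 (2006).

\bibitem{BBL} Borcea J., Br\"and\'en P., Liggett T. M., \textit{Negative dependence and the geometry of polynomials}, J. Amer. Math. Soc. 22, 521--567 (2009).

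\bibitem{BR} Bratteli O., Robinson D. W., \textit{Operator algebras and quantum statistical mechanics I, II}, 2nd ed., Springer (1987, 1997).

\bibitem{DvdV} Drago N., van de Ven C. J. F., \textit{Strict deformation quantization and local spin interactions}, arXiv:2210.10697 (2022).

\bibitem{FP} Fr\"ohlich J., Pfister C.-E., \textit{Spin waves, vortices, and the structure of equilibrium states in the classical XY model}, Commun. Math. Phys. 89, 303--327 (1983).

\bibitem{HS} Hurst C. A., Sherman S., \textit{Griffiths' theorems for the ferromagnetic Heisenberg model}, Phys. Rev. Lett. 22, 1357--1358 (1969).

\bibitem{Israel} Israel R. B., \textit{Convexity in the theory of lattice gases}, Princeton University Press (1979).

\bibitem{LMV} Landsman K., Moretti V., van de Ven C. J. F., \textit{Strict deformation quantization of the state space of $M_k(\mathbb C)$ with applications to the Curie--Weiss model}, Rev. Math. Phys. 32, 2050031 (2020).

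\bibitem{Marton} Marton K., \textit{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32, 445--446 (1986).

\bibitem{MW} Mermin N. D., Wagner H., \textit{Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models}, Phys. Rev. Lett. 17, 1133--1136 (1966).

\bibitem{Nachtergaele} Nachtergaele B., \textit{Quasi-state decompositions for quantum spin systems}, in Probability Theory and Mathematical Statistics (Vilnius, 1993), VSP/TEV (1994).

\bibitem{Newman} Newman C. M., \textit{Asymptotic independence and limit theorems for positively and negatively dependent random variables}, IMS Lecture Notes Monogr. Ser. 5, 127--140 (1984).

\bibitem{OA1} OpenAI, \textit{Spontaneous magnetization in the quantum Heisenberg ferromagnet}, preprint, \texttt{github.com/openai/math} (September 2026).

\bibitem{OA2} OpenAI, \textit{The spherical magnetization law for the three-dimensional quantum Heisenberg ferromagnet}, preprint, \texttt{github.com/openai/math} (October 2026).

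\bibitem{RT} Raghavendra P., Tan N., \textit{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms, 373--387 (2012).

\bibitem{Raoufi} Raoufi A., \textit{Translation-invariant Gibbs states of the Ising model: general setting}, Ann. Probab. 48, 760--777 (2020).

\bibitem{Sussmann} Sussmann H. J., \textit{A general theorem on local controllability}, SIAM J. Control Optim. 25, 158--194 (1987).

\bibitem{SF} Suzuki M., Fisher M. E., \textit{Zeros of the partition function for the Heisenberg, ferroelectric, and general Ising models}, J. Math. Phys. 12, 235--246 (1971).

\bibitem{Toth} T\'oth B., \textit{Improved lower bound on the thermodynamic pressure of the spin 1/2 Heisenberg ferromagnet}, Lett. Math. Phys. 28, 75--84 (1993).

\bibitem{vdV} van de Ven C. J. F., \textit{Gibbs states and their classical limit}, arXiv:2211.01755 (2022).

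\bibitem{Wagner} Wagner D. G., \textit{Multivariate stable polynomials: theory and applications}, Bull. Amer. Math. Soc. 48, 53--84 (2011).

\end{thebibliography}
\end{document}
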